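\documentclass{amsart}
\usepackage{amsmath,amssymb}

\def\R{\mathbf{R}}
\def\C{\mathbf{C}}
\def\eps{\varepsilon}
\def\N{\mathcal{N}}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}

\begin{document}

\title[Blowup of wave maps in high dimension]{Blowup of wave maps in high dimension. Small oscillation and arbitrary analytic targets of revolution}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{35L71, 35B44, 58J45}

\begin{abstract}
We prove that wave maps from $\R^{1+n}$ into any non-flat, real-analytic, rotationally symmetric manifold can blow up from smooth data once $n$ is large enough. Thus, among such targets, and also among locally symmetric targets, large data global regularity holds in every dimension only in the flat case. The singularity is local in the target: in the backward light cone the solution stays within $O(n^{-1/2})$ of a point, and its derivative is $O(n^{-1/2}/(T-t))$. The solutions are self-similar up to a rotation and are not radial. We build them from symmetric polynomials in many variables, on which the Laplacian has a simple limit as $n\to\infty$.
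\end{abstract}

\maketitle

\section{Introduction}

Let $N$ be a Riemannian manifold of dimension $m\geq 2$, and give $\R^{1+n}$ the Minkowski metric $\mathrm{diag}(-1,1,\dots,1)$. A \emph{wave map} is a smooth map $\phi$ from a region of $\R^{1+n}$ to $N$ which satisfies $\mathbf D^\alpha\partial_\alpha\phi=0$, where $\mathbf D$ is the pull-back of the Levi-Civita connection. We call the initial data $(\phi(0),\partial_t\phi(0))$ \emph{classical} if it is smooth, with constant position and zero velocity outside a compact set. We say that $N$ is \emph{regular in dimension $n$} if all classical data launch wave maps defined on the whole of $\R^{1+n}$.

Tao \cite{tao1}, \cite{tao2} proved that for the sphere, classical data which is small in the critical space $\dot H^{n/2}\times\dot H^{n/2-1}$ gives a global smooth solution. This was extended to general targets in \cite{kr}, \cite{tataru}, among other works, so the small data theory does not distinguish between targets. The natural next question is for which targets the smallness hypothesis can be dropped.

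When $n=2$ the answer involves harmonic spheres. Hyperbolic surfaces are regular \cite{ks}, and so is any closed target without non-constant harmonic two-spheres \cite{st}. Colbrook \cite{colbrook} has recently proved the converse for $m=2,3$, and for generic metrics when $m\geq4$.

When $n\geq 3$ the literature consists mainly of examples. Shatah \cite{shatah} found self-similar blowup for the sphere; see \cite{bb} for an explicit solution in each dimension, and \cite{germain}, \cite{dsw} for other targets with an equator. Blowup for certain convex targets appears in \cite{stz}, \cite{cst}. For certain negatively curved targets it appears in \cite{cst} ($n=7$), \cite{dg} ($n\geq8$) and \cite{wei} ($n=6$). All of these targets are rotationally symmetric, and the solutions are equivariant. In each case the target either has an equator or is specially chosen to carry the solution.

In this paper we show that in high dimension no special choice is needed. Call $N$ an \emph{analytic manifold of revolution near $o\in N$} if in geodesic polar co-ordinates near $o$ its metric is $dr^2+g(r)^2d\sigma^2$, where $d\sigma^2$ is the round metric on $S^{m-1}$, and $g$ is odd and real-analytic near $0$ with $g'(0)=1$. Each two-plane through $o$ is then totally geodesic, with metric $dr^2+g(r)^2d\vartheta^2$. On such a surface, the co-ordinate
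$$ w:=re^{i\vartheta}\exp\int_0^r\Big(\frac1{g(r')}-\frac1{r'}\Big)\,dr' $$
turns the metric into $e^{\Phi(|w|^2)}|dw|^2$, with $\Phi$ real-analytic near $0$. The wave map equation becomes
\begin{equation}\label{wm}
\partial_t^2w-\Delta w+F(|w|^2)\,\bar w\,\big((\partial_tw)^2-\nabla w\cdot\nabla w\big)=0,\qquad F:=\Phi',
\end{equation}
where the dot product is complex bilinear. If $N$ is not flat near $o$ then $\Phi$ is not constant, so that
\begin{equation}\label{taylor}
F(s)=\kappa s^{q-1}+O(s^q)
\end{equation}
for some integer $q\geq1$ and some real $\kappa\neq0$. The curvature of the surface has the sign of $-\kappa$ on a punctured neighbourhood of $o$.

We can now state our theorem.

\begin{theorem}\label{main}
Let $N$ be an analytic manifold of revolution near $o$ which is not flat near $o$. Then there are constants $n_0$, $C$, depending only on $N$, with the following property. For each $n\geq n_0$ there is a wave map $\phi$ on the region $\{0\leq t<1,\ |x|\leq 2(1-t)\}$, taking values in a two-plane through $o$, which is given in the co-ordinate $w$ by
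\begin{equation}\label{ansatz}
w(t,x)=(1-t)^{-i\omega}\,W\Big(\frac{x}{1-t}\Big).
\end{equation}
Here $W$ is real-analytic and non-constant, and $0\leq\omega\leq5$, with $\omega=0$ if $\kappa<0$. Throughout this region
\begin{equation}\label{small}
\operatorname{dist}(\phi(t,x),o)+(1-t)\,|\nabla_{t,x}\phi(t,x)|\leq Cn^{-1/2}.
\end{equation}
Consequently there is classical data, obeying \eqref{small} at $t=0$ on all of $\R^n$, which has no smooth solution on $[0,1]\times\R^n$.
\end{theorem}

\begin{corollary}\label{class}
Let $N$ be complete, connected and real-analytic. Suppose that $N$ is either a manifold of revolution near some point, or locally symmetric. Then $N$ is regular in every dimension if and only if it is flat.
\end{corollary}

Theorem \ref{main} only involves the germ of the metric at $o$. The curvature may have either sign, and may vanish at $o$ to any finite order. The conclusion passes to any manifold which contains such a germ as a totally geodesic submanifold. This is quite different from the case $n=2$. It is also different from the elliptic theory, in which harmonic maps into a small convex ball are smooth in every dimension \cite{hkw}.

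The theorem has content even for the round sphere $S^2$. It shows that no $L^\infty$ or Lipschitz smallness condition which is uniform in $n$ can replace the hypothesis of \cite{tao1}. The closest earlier example in this respect is that of Bizo\'n and Biernat \cite{bb}, which also stays within $O(n^{-1/2})$ of a point in the light cone. However, its target $S^n$ changes with $n$, and it has $(1-t)|\nabla\phi(t,0)|\geq2$.

We expect Corollary \ref{class} to hold without any symmetry assumption, but we have not been able to prove this. Without symmetry, the profile acquires components of low degree on which we cannot invert the linearized equation. We also use analyticity in an essential way. We do not compute $n_0$, and we do not address stability, or whether blowup with arbitrarily small oscillation can occur in a fixed dimension.

Several of our tools have precedents. Solutions which are self-similar up to a phase were used in gravitational collapse by Hirschmann and Eardley \cite{he}. They were also the numerical starting point for Cadiot, Ionescu and Palasek \cite{cip} in their computer-assisted work on the defocusing wave equation. As in \cite{cip}, we enforce smoothness across the light cone by working in a weighted $\ell^1$ algebra of coefficients, on which the linear operator is triangular. Our large $n$ limit of the Laplacian is in the spirit of the limit for trace polynomials in \cite{dhk}, and of the Gaussian limit for symmetric statistics in \cite{dm}. The new point is that this limit, applied to a harmonic of high degree, produces an exponentially large amplification, which makes the blowup problem perturbative.

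We finish the introduction with an informal description of this mechanism. Identify $\R^{2k}$ with $\C^k$, take a large integer $\ell$, and set
$$ \xi:=\frac{|z|^2}{4k},\qquad X:=\frac{z_1^\ell+\dots+z_k^\ell}{\sqrt{4^\ell\,\ell!\,k}}. $$
The polynomial $X$ is harmonic, and is $O(k^{-1/2})$ on the unit ball. When $k$ is very large, the law of large numbers suggests replacing $\frac1k\sum_j|z_j|^{2\ell-2}$ by a multiple of $\xi^{\ell-1}$. The Laplacian then acts on functions of $\xi$, $X$, $\bar X$ as
\begin{equation}\label{limit}
\Delta_\infty:=\partial_\xi+\ell\xi^{\ell-1}\partial_X\partial_{\bar X}.
\end{equation}

With this Laplacian, the linear part of \eqref{wm} has a formal solution of the form \eqref{ansatz} with $W=X\sum_jc_j\xi^j$. This series diverges, as it should, since free waves do not blow up. We would like the non-linearity to cut the series off. For a suitable radius $R$, the terms $|c_j|R^j$ rise to a peak, then fall by a factor $\Gamma$ which is exponentially large in $\ell$, and only afterwards grow to infinity. A forcing term placed at the bottom of the trough therefore produces a response which is $\Gamma$ times larger at the peak.

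The leading non-linearity has order $p:=2q+1$, and we choose $R$ so that the $p$-th power of the peak lands exactly in the trough. A wave of size $\eps$ then reproduces itself when $\Gamma\eps^p\approx\eps$. Thus $\eps$ is exponentially small, and the remaining Taylor coefficients of $F$ are negligible. In going once around this loop the wave acquires the phase $-\operatorname{sgn}(\kappa)p^{-i\omega}$. We make this phase equal to $1$ by taking $\omega=0$ in positive curvature, and $\omega\approx\pi/\log p$ in negative curvature.

For finite $k$ the variables $\xi$, $X$, $\bar X$ do not form a closed system, and infinitely many other power sums appear. The rotational symmetry of the target ensures that all the resulting modes have higher degree than $X$. They are therefore amplified less, and can be iterated away.

\section{Power sums and a Banach algebra}\label{algebra-sec}

From now on $F$ is fixed, $p:=2q+1$, and $\ell$ is a large multiple of $2p$. We write $A\lesssim B$ or $A=O(B)$ for $|A|\leq CB$, where $C$ depends only on $F$; further dependence is shown by a subscript. The letter $c$ denotes small positive constants depending only on $F$, and $\ell^{O(1)}$ denotes a quantity between $\ell^{-C}$ and $\ell^C$. The integer $k$ is always taken large depending on $\ell$.

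Call a pair $(a,b)\neq(0,0)$ of non-negative integers \emph{admissible} if $a\equiv b \pmod \ell$. Let $\mathcal P$ be the ring of complex polynomials in independent variables $Y_{ab}$, one for each admissible pair. We write
$$ \xi:=Y_{11},\qquad X:=Y_{\ell0},\qquad \bar X:=Y_{0\ell}, $$
and call all the other variables \emph{auxiliary}. We give $Y_{ab}$ the \emph{degree} $a+b$ and the \emph{charge} $(a-b)/\ell$, and extend both additively to monomials. The degree of a monomial is even, and is at least $\ell$ times the sum of the absolute values of the charges of its factors. We let $f\mapsto\bar f$ be the antilinear ring involution with $\overline{Y_{ab}}=Y_{ba}$.

Set
\begin{equation}\label{radius}
R:=\frac{p}{2(p+1)^2\ell},\qquad \rho:=(8pR^\ell)^{1/2}.
\end{equation}
Give $\xi$ the weight $R$, give $X$ and $\bar X$ the weight $\rho$, and give each auxiliary variable the weight $1$. The weight $[\mu]$ of a monomial $\mu$ is the product of the weights of its factors. For $\sigma=0,1,2$, let $\mathcal A_\sigma$ be the completion of $\mathcal P$ in the norm
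$$ \Big\|\sum_\mu f_\mu\,\mu\Big\|_\sigma:=\sum_\mu|f_\mu|\,(1+\deg\mu)^\sigma\,[\mu]. $$
These are Banach algebras, on which conjugation is an isometry. Let $V_\sigma\subset\mathcal A_\sigma$ be the closed span of the monomials of charge $1$.

We now turn these formal series into functions on $\R^{2k}=\C^k$. The power sums $P_{ab}:=\sum_{j=1}^kz_j^a\bar z_j^b$ satisfy $P_{00}=k$ and
\begin{equation}\label{power}
\Delta P_{ab}=4ab\,P_{a-1,b-1},\qquad \nabla P_{ab}\cdot\nabla P_{a'b'}=2(ab'+a'b)\,P_{a+a'-1,\,b+b'-1}.
\end{equation}
(A term with a negative index always has coefficient zero.) Put
$$ \gamma_a:=4^aa!,\qquad M:=\log k,\qquad M_{ab}:=M^{a+b+1-2\ell}. $$
Define $\Theta_{ab}\in\mathcal P$ by
$$ \Theta_{00}:=1,\qquad \Theta_{11}:=4\xi,\qquad \Theta_{\ell0}:=(\gamma_\ell/k)^{1/2}X,\qquad \Theta_{0\ell}:=(\gamma_\ell/k)^{1/2}\bar X, $$
and, when $Y_{ab}$ is auxiliary, by
$$ \Theta_{ab}:=\begin{cases}M_{aa}Y_{aa}+\gamma_a\xi^a&\text{if } 2\leq a=b<\ell,\\ M_{ab}Y_{ab}&\text{otherwise.}\end{cases} $$
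This change of variables is triangular and preserves degree and charge. So the $\Theta_{ab}$ with $(a,b)$ admissible also generate $\mathcal P$ freely. Let $\pi_k$ be the algebra homomorphism from $\mathcal P$ to the polynomials on $\R^{2k}$ with
$$ \pi_k\Theta_{ab}=P_{ab}/k. $$
It preserves degrees and commutes with conjugation.

\begin{lemma}\label{realize}
Let $k$ be large depending on $\ell$.
\begin{itemize}
\item[(i)] The map $\pi_k$ extends to a continuous homomorphism from $\mathcal A_0$ to the bounded holomorphic functions on the ball $\{x\in\C^{2k}:|x|<3\}$. If $f$ has no constant term, then $|\pi_kf|\lesssim_\ell k^{-1/2}\|f\|_0$ on this ball.
\item[(ii)] The map $\pi_k$ is injective on the polynomials of degree at most $2\ell$.
\end{itemize}
\end{lemma}

\begin{proof}
Extend $z_j=x_{2j-1}+ix_{2j}$ and $\bar z_j=x_{2j-1}-ix_{2j}$ holomorphically. On the ball we have $\sum_j(|z_j|^2+|\bar z_j|^2)\leq 25$. Since $a+b\geq2$, this gives $|P_{ab}|\leq5^{a+b}$. Hence $\pi_k\xi=O(k^{-1})$ and $\pi_kX,\pi_k\bar X=O_\ell(k^{-1/2})$. Once $M\geq5$ we also have $\pi_kY_{ab}=O_\ell(M^{2\ell}k^{-1})$, uniformly over the auxiliary variables. Thus every variable is bounded by $O_\ell(k^{-1/2})$ times its weight, and (i) follows.

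For (ii), write a non-zero polynomial of degree at most $2\ell$ in terms of the $\Theta_{ab}$. Choose a product $\Theta_{a_1b_1}\cdots\Theta_{a_sb_s}$ occurring in it with $s$ maximal; then $s\leq\ell\leq k$. The monomial $\prod_{j=1}^sz_j^{a_j}\bar z_j^{b_j}$ occurs in the image of this product, and in the image of no other product with at most $s$ factors.
\end{proof}

Following \eqref{power}, let $B_k$ be the symmetric bilinear map on $\mathcal P$ which is a derivation in each argument and satisfies
\begin{equation}\label{bk}
B_k(\Theta_{ab},\Theta_{a'b'})=\frac2k(ab'+a'b)\,\Theta_{a+a'-1,\,b+b'-1}.
\end{equation}
Let $\Delta_k$ be the second order operator on $\mathcal P$ determined by
\begin{equation}\label{deltak}
\Delta_k\Theta_{ab}=4ab\,\Theta_{a-1,b-1},\qquad \Delta_k(fg)=f\Delta_kg+g\Delta_kf+2B_k(f,g).
\end{equation}
Both operations preserve the total charge and lower the total degree by two, and
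\begin{equation}\label{intertwine}
\pi_k\Delta_kf=\Delta\pi_kf,\qquad \pi_kB_k(f,g)=\nabla\pi_kf\cdot\nabla\pi_kg.
\end{equation}
For $k=\infty$ we define $\Delta_\infty$ by \eqref{limit}, treating the auxiliary variables as constants, and set
$$ B_\infty(f,g):=\frac\ell2\,\xi^{\ell-1}\big(\partial_Xf\,\partial_{\bar X}g+\partial_{\bar X}f\,\partial_Xg\big). $$
These obey the same product rule. A monomial of degree $d$ contains $X$ and $\bar X$ at most $d/\ell$ times, so \eqref{radius} gives
\begin{equation}\label{binfty}
\|B_\infty(f,g)\|_0\lesssim\|f\|_1\|g\|_1,\qquad \|\Delta_\infty f\|_0\lesssim\ell\,\|f\|_2.
\end{equation}
Proposition \ref{large-k} below shows that $B_k$ and $\Delta_k$ are bounded between the same spaces. By Lemma \ref{realize}, the identities \eqref{intertwine} then extend to $f,g\in\mathcal A_2$.

\section{The main proposition}\label{main-sec}

Given $0\leq\omega\leq5$, let $D$ be the operator which multiplies each monomial $\mu$ of charge $1$ by $\deg\mu+i\omega$. Fix $0<\delta_0<1$ so that the Taylor series of $F$ has radius of convergence larger than $4\delta_0^2$. For $u\in V_2$ with $\|u\|_2\leq\delta_0$, and for $k$ finite or infinite, define
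$$ \N_k(u):=F(u\bar u)\,\bar u\,\big((Du)^2-B_k(u,u)\big)\in V_0. $$

\begin{proposition}[Main Proposition]\label{main-prop}
Let $\ell$ be a sufficiently large multiple of $2p$, and let $k$ be sufficiently large depending on $\ell$. Then there exist $0\leq\omega\leq5$ and $u\in V_2$ with $\|u\|_2\leq\delta_0$ such that
\begin{equation}\label{profile}
D(D+1)u-\Delta_ku+\N_k(u)=0,
\end{equation}
and such that $u$ has a non-zero term of degree at most $2\ell$. If $\kappa<0$, one can take $\omega=0$.
\end{proposition}

Let us first see how this implies Theorem \ref{main}. Fix $\ell$, take $k:=\lfloor n/2\rfloor$, and let $W:=\pi_ku$. If $n$ is odd, we regard $W$ as independent of the last variable. The operator $(1-t)\partial_t$ acts on the profile in \eqref{ansatz} as $x\cdot\nabla+i\omega$, which corresponds to $D$. Hence $(1-t)^2\partial_t^2$ corresponds to $D(D+1)$. Applying $\pi_k$ to \eqref{profile} and using \eqref{intertwine}, we see that \eqref{ansatz} solves \eqref{wm}. Since the two-plane is totally geodesic, we obtain a wave map $\phi$ into $N$.

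The bound \eqref{small} follows from Lemma \ref{realize}(i) and Cauchy's estimate on complex lines, whose constant does not depend on the dimension. We have $W(0)=0$, while by Lemma \ref{realize}(ii) the Taylor series of $W$ is not zero. So $W$ is not constant on the unit ball, and
$$ \sup_{|x|\leq1-t}|\nabla_x\phi(t,x)|=\frac{c_n}{1-t} $$
for some $c_n>0$.

Now multiply $w(0)$ and $\partial_tw(0)$ by a fixed smooth function of $|x|$ which equals $1$ for $|x|\leq1$ and vanishes for $|x|\geq3/2$. This gives classical data obeying \eqref{small}, after increasing $C$. By finite speed of propagation \cite{ss}, any smooth solution with this data agrees with $\phi$ on $\{|x|\leq1-t\}$. It therefore cannot be smooth at $(1,0)$. This proves Theorem \ref{main}.

We next deduce Corollary \ref{class}. If $N$ is flat, we lift the data to the universal cover $\R^m$ and solve the linear wave equation. If $N$ is not flat, then by analyticity it is not flat near any point, and Theorem \ref{main} covers manifolds of revolution. In the locally symmetric case, choose a two-plane in some tangent space which maximizes the absolute value of the sectional curvature. The first variation shows that this plane is invariant under the curvature tensor. It is therefore tangent to a totally geodesic surface of constant non-zero curvature \cite[Chapter IV, \S7]{helgason}, and we apply Theorem \ref{main} to that surface.

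The rest of the paper proves Proposition \ref{main-prop}. In Section \ref{limit-sec} we compare $\Delta_k$ with $\Delta_\infty$. In Section \ref{linear-sec} we invert $D(D+1)-\Delta_\infty$, and isolate the finite rank part of the inverse which carries the amplification. In Section \ref{loop-sec} we compute how this part acts on the leading non-linearity. In Section \ref{end-sec} we solve \eqref{profile} by a Lyapunov--Schmidt reduction.

\section{The limit of large dimension}\label{limit-sec}

\begin{proposition}\label{large-k}
For $k$ large depending on $\ell$ we have
$$ \|(\Delta_k-\Delta_\infty)f\|_0\lesssim_\ell\frac{\|f\|_2}{\log k},\qquad \|(B_k-B_\infty)(f,g)\|_0\lesssim_\ell\frac{\|f\|_1\|g\|_1}{\log k}. $$
\end{proposition}

\begin{proof}
In this proof all constants may depend on $\ell$. In particular, the weights of all the variables are comparable to $1$. It is enough to treat monomials. By the product rules, it then suffices to show that
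\begin{equation}\label{generators}
\|(\Delta_k-\Delta_\infty)Y\|_0\lesssim\frac{(\deg Y)^2}{M},\qquad \|(B_k-B_\infty)(Y,Y')\|_0\lesssim\frac{\deg Y\deg Y'}{M}
\end{equation}
for all variables $Y$, $Y'$.

We start with the second bound. We have $\|\Theta_{ab}\|_0\lesssim M^{a+b}$ for all $(a,b)$, so \eqref{bk} gives
$$ \|B_k(\Theta_{ab},\Theta_{a'b'})\|_0\lesssim k^{-1}(a+b)(a'+b')\,M^{a+b}M^{a'+b'}. $$
Solving for $Y_{ab}$ in terms of $\Theta_{ab}$ and $\Theta_{11}$, we find polynomials $f_{ab}$, $f'_{ab}$ such that
$$ \partial Y_{ab}=f_{ab}\,\partial\Theta_{ab}+f'_{ab}\,\partial\Theta_{11} $$
for every derivation $\partial$. Here $f'_{ab}=0$ unless $2\leq a=b<\ell$. The quantity $M^{a+b}\|f_{ab}\|_0+M^2\|f'_{ab}\|_0$ is $O(k^{1/2}M^{2\ell})$ if $Y_{ab}$ is $X$ or $\bar X$, and is $O(M^{2\ell})$ otherwise. So unless $Y$ and $Y'$ both lie in $\{X,\bar X\}$, we have
$$ \|B_k(Y,Y')\|_0\lesssim k^{-1/2}M^{4\ell}\deg Y\deg Y',\qquad B_\infty(Y,Y')=0, $$
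which is more than enough. Both $B_k$ and $B_\infty$ vanish on $(X,X)$ and on $(\bar X,\bar X)$. Finally,
$$ B_k(X,\bar X)=\frac{2\ell^2}{\gamma_\ell}\Theta_{\ell-1,\ell-1}=B_\infty(X,\bar X)+\frac{2\ell^2}{\gamma_\ell M}Y_{\ell-1,\ell-1}. $$
This proves the second bound in \eqref{generators}.

The operators $\Delta_k$ and $\Delta_\infty$ agree on $\xi$, $X$, $\bar X$. So for the first bound we may take $Y=Y_{ab}$ auxiliary, in which case $\Delta_\infty Y=0$.

Suppose first that $2\leq a=b<\ell$. Since $B_k(\xi,\xi)=\xi/k$, we have $\Delta_k\xi^a=a(1+\frac{a-1}k)\xi^{a-1}$. As $a\gamma_a=4a^2\gamma_{a-1}$, it follows that
$$ M_{aa}\Delta_kY_{aa}=4a^2\big(\Theta_{a-1,a-1}-\gamma_{a-1}\xi^{a-1}\big)-\frac{a(a-1)\gamma_a}{k}\,\xi^{a-1}. $$
The expression in parentheses is $M_{a-1,a-1}Y_{a-1,a-1}$ if $a\geq3$, and is zero if $a=2$. Thus $\|\Delta_kY_{aa}\|_0\lesssim M^{-2}+M^{2\ell}k^{-1}$.

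In all other cases $\Delta_kY_{ab}=4ab\,\Theta_{a-1,b-1}/M_{ab}$, and we may assume that $ab\neq0$. The norm of this expression is $O(k^{-1/2}M^{2\ell})$ if $(a-1,b-1)$ is $(\ell,0)$ or $(0,\ell)$. It is $O(M^{-1})$ if $a=b=\ell$, and it equals $4abM^{-2}$ in the remaining cases. This gives the first bound in \eqref{generators}.
\end{proof}

\section{Inverting the linear operator}\label{linear-sec}

All estimates in this section and the next are uniform in $0\leq\omega\leq5$. We write $\nu:=\ell+i\omega$ and $(\nu)_j:=\nu(\nu+1)\cdots(\nu+j-1)$.

A monomial of charge $1$ has degree $\ell+2j$ for some integer $j\geq0$, which we call its \emph{level}. On level $j$ we have $D=\nu+2j$, and $\Delta_\infty$ lowers the level by one. Each monomial of charge $1$ can be written uniquely as
\begin{equation}\label{stem}
\mu=U\,(X\bar X)^s\,\xi^h,
\end{equation}
where $U$ is divisible by neither $\xi$ nor $X\bar X$. We call $U$ the \emph{stem} of $\mu$. If $U$ has level $\delta$, then $\mu$ has level $\delta+s\ell+h$. Observe that $\Delta_\infty$ preserves stems.

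Let $K:=(D(D+1))^{-1}$, and define
$$ G:=\sum_{r\geq0}(K\Delta_\infty)^rK. $$
On polynomials of charge $1$ this sum is finite, and
\begin{equation}\label{inverse}
(D(D+1)-\Delta_\infty)\,G=1.
\end{equation}
For $0\leq j\leq J$, the part of $G$ which maps level $J$ to level $j$ is
\begin{equation}\label{blocks}
G_{jJ}=\frac{(\nu)_{2j}}{(\nu)_{2J+2}}\,\Delta_\infty^{J-j}.
\end{equation}

We shall need the four levels
$$ j_-:=\frac{\ell}{2p}\ <\ j_0:=\frac\ell2\ <\ j_+:=\frac{p\ell}2\ <\ j_*:=\frac{(8p-1)\ell}2. $$
The levels $j_-$ and $j_+$ are the peak and the trough from the introduction. Define
$$ c_j:=\frac{(\nu)_{2j}}{j!},\qquad b_j:=\begin{cases}|c_j|R^j&\text{if }j\leq j_*,\\ 2^{j-j_*}b_{j_*}&\text{if }j>j_*.\end{cases} $$

\begin{lemma}\label{block-lemma}
If $f$ has level $J$ and $0\leq j\leq J$, then $\|G_{jJ}f\|_2\lesssim(b_j/b_J)\|f\|_0$.
\end{lemma}

\begin{proof}
Let $\mu$ be as in \eqref{stem}, of level $J\geq1$. The exponents of $X$ and $\bar X$ in $\mu$ are $s$ and $s'$ in some order, where $s\leq s'\leq1+2J/\ell$. By \eqref{limit}, \eqref{radius} and the inequality $h+s\ell\leq J$,
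$$ \frac{\|\Delta_\infty\mu\|_0}{\|\mu\|_0}=\frac1R\Big(h+\frac{\ell ss'}{8p}\Big)\leq\frac JR\max\Big(1,\frac{\ell+2J}{8p\ell}\Big). $$
If $J\leq j_*$ the maximum equals $1$, and so
$$ \frac{\|K\Delta_\infty\mu\|_0}{\|\mu\|_0}\leq\frac{J}{R\,|\nu+2J-2|\,|\nu+2J-1|}=\frac{b_{J-1}}{b_J}. $$
If $J>j_*$, we use $J(\ell+2J)\leq(\ell+2J-2)^2$ to bound the same ratio by
$$ \frac1{8p\ell R}=\frac{(p+1)^2}{4p^2}\leq\frac12=\frac{b_{J-1}}{b_J}. $$
We now multiply these bounds together. The remaining factor of $K$ in $G_{jJ}$ acts on level $J$, and absorbs the weight $(1+\ell+2j)^2$.
\end{proof}

Next we describe the sequence $b_j$. For $0\leq j<j_*$ and $y:=(j+1)/\ell$ we have
$$ \frac{b_{j+1}}{b_j}=\frac{p(1+2y)^2}{2(p+1)^2y}\,\big(1+O(1/\ell)\big). $$
Taking logarithms and comparing the sum with an integral, we obtain
\begin{equation}\label{shape}
b_j=\ell^{O(1)}e^{\ell\Psi(j/\ell)}\quad(0\leq j\leq j_*),\qquad \Psi(x):=\int_0^x\log\frac{p(1+2y)^2}{2(p+1)^2y}\,dy.
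\end{equation}
We have the factorization
$$ p(1+2y)^2-2(p+1)^2y=(2py-1)(2y-p). $$
Thus $\Psi$ increases up to a non-degenerate maximum at $1/(2p)$, decreases strictly until $p/2$, and increases afterwards. Set
$$ \Gamma:=\exp\Big(\ell\,\Psi\big(\tfrac1{2p}\big)-\ell\,\Psi\big(\tfrac p2\big)\Big). $$
Then $\Gamma\geq e^{c\ell}$ and $b_{j_-}/b_{j_+}=\ell^{O(1)}\Gamma$. We also have
\begin{equation}\label{peak}
b_j\leq\ell^{O(1)}e^{-c(j-j_-)^2/\ell}\,b_{j_-}\quad(j\leq j_0),\qquad b_J^{-1}\leq\ell^{O(1)}b_{j_+}^{-1}\quad(J\geq j_0).
\end{equation}

We split $G=G^\sharp+G^\flat$, where
$$ G^\sharp:=\sum_{j\leq j_0\leq J}G_{jJ} $$
collects the blocks which pass through the level $j_0$.

\begin{lemma}\label{split}
As operators from $V_0$ to $V_2$,
$$ \|G^\sharp\|\leq\ell^{O(1)}\Gamma,\qquad \|G^\flat\|\lesssim e^{-c\ell}\,\Gamma. $$
In particular, \eqref{inverse} holds on $V_0$.
\end{lemma}

\begin{proof}
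By Lemma \ref{block-lemma} it suffices to bound $\sum_jb_j/b_J$ uniformly in $J$, where $j$ runs over the relevant blocks. For $G^\sharp$ this follows from \eqref{peak}.

For $G^\flat$ we have either $j\leq J<j_0$ or $j_0<j\leq J$. If $J\leq j_*$, then
$$ \Psi(j/\ell)-\Psi(J/\ell)\leq\max\Big(\Psi\big(\tfrac1{2p}\big)-\Psi\big(\tfrac12\big),\ \Psi\big(\tfrac12\big)-\Psi\big(\tfrac p2\big)\Big). $$
The right-hand side is strictly less than $\Psi(\frac1{2p})-\Psi(\frac p2)$, so the claim follows from \eqref{shape}. If $J>j_*$, the sum exceeds the one for $J=j_*$ by at most $2$.
\end{proof}

The operator $G^\sharp$ has finite rank, and can be computed exactly. Call a stem \emph{low} if its level $\delta$ is at most $j_0$. A low stem has charge $1$ and degree less than $3\ell$, so it has exactly one factor of non-zero charge, and this factor has charge $1$. There are thus two kinds of low stem:
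\begin{itemize}
\item[(a)] $U=ZX$, where $Z$ is a (possibly empty) product of auxiliary variables $Y_{aa}$, so that $\bar Z=Z$;
\item[(b)] $U$ is a product of auxiliary variables.
\end{itemize}
The only stem of level $0$ is $X$. For a low stem $U$ of level $\delta$ we define
$$ e_U:=\sum_{j=\delta}^{j_0}\frac{(\nu)_{2j}}{(j-\delta)!}\,U\xi^{j-\delta}. $$
In particular $e_X=X\sum_{j\leq j_0}c_j\xi^j$ is a truncation of the formal free wave.

\begin{lemma}\label{rank}
Let $\mu=U(X\bar X)^s\xi^h$ have level $J\geq j_0$, and let its stem $U$ have level $\delta$. If $U$ is not low, then $G^\sharp\mu=0$. If $U$ is low, then
$$ G^\sharp\mu=\beta\,\frac{(J-\delta)!}{(\nu)_{2J+2}}\,e_U, $$
where $\beta=(s+1)!$ in case \textup{(a)} and $\beta=s!$ in case \textup{(b)}.
\end{lemma}

\begin{proof}
The first claim holds because $G$ preserves stems. Suppose that $U$ is low. The only monomial of level $j_0$ with stem $U$ is $U\xi^{j_0-\delta}$, and $K\Delta_\infty$ sends each term of $e_U$ to the one below it. Hence $G^\sharp\mu$ is a multiple of $e_U$, which we can identify from its component of level $\delta$.

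Writing $H:=\partial_X\partial_{\bar X}$, we have $\Delta_\infty=e^{-\xi^\ell H}\partial_\xi e^{\xi^\ell H}$ on polynomials. Since $J-\delta=s\ell+h$ and $\Delta_\infty^{J-\delta}\mu$ does not involve $\xi$, we get
$$ \Delta_\infty^{J-\delta}\mu=\partial_\xi^{J-\delta}\big(e^{\xi^\ell H}\mu\big)\Big|_{\xi=0}=\frac{(J-\delta)!}{s!}\,H^s\big(U(X\bar X)^s\big)=\beta\,(J-\delta)!\,U. $$
The claim now follows from \eqref{blocks}.
\end{proof}

Accordingly we write
\begin{equation}\label{three}
Gf=\lambda(f)\,e_X+G^1f+G^\flat f.
\end{equation}
Here $\lambda(f)e_X$ is $G^\sharp$ applied to the part of $f$ with stem $X$, and $G^1f$ is $G^\sharp$ applied to the rest of $f$. By Lemma \ref{split},
\begin{equation}\label{sharp}
|\lambda(f)|\,\|e_X\|_2+\|G^1f\|_2\leq\ell^{O(1)}\,\Gamma\,\|f\|_0.
\end{equation}

\section{The leading non-linearity}\label{loop-sec}

By \eqref{taylor}, the leading part of $\N_\infty$ is the homogeneous expression
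$$ \N_0(u):=\kappa\,u^{q-1}\bar u^q\big((Du)^2-B_\infty(u,u)\big) $$
of order $p$. None of the $e_U$ involves $\bar X$, so $B_\infty$ vanishes on any pair of them. This term therefore plays no role in the present section.

Let $\mathbf j=(j_1,\dots,j_p)$ range over $\{0,\dots,j_0\}^p$, and set $J(\mathbf j):=q\ell+j_1+\dots+j_p$. Note that $j_0<J(\mathbf j)<j_*$. Expanding $\N_0(e_X)$ and applying Lemma \ref{rank}, we find that
$$ \lambda(\N_0(e_X))=\kappa S,\qquad S:=\sum_{\mathbf j}S_{\mathbf j}, $$
where, with $J=J(\mathbf j)$,
$$ S_{\mathbf j}:=(q+1)!\,(\nu+2j_1)(\nu+2j_2)\;c_{j_1}\cdots c_{j_{q+1}}\;\overline{c_{j_{q+2}}}\cdots\overline{c_{j_p}}\;\frac{J!}{(\nu)_{2J+2}}. $$
Let $S_*:=\sum_{\mathbf j}|S_{\mathbf j}|$. The next lemma shows that there is almost no cancellation in $S$.

\begin{lemma}\label{phase}
We have $S_*=\ell^{O(1)}\,\Gamma\,\|e_X\|_2^{2q}$ and
$$ S=\big(p^{-i\omega}+O(\ell^{-1/3})\big)S_*. $$
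\end{lemma}

\begin{proof}
By the definition of $b_j$, the quantity $|S_{\mathbf j}|$ is comparable to
$$ R^{q\ell}\,b_{j_1}\cdots b_{j_p}/b_{J(\mathbf j)}. $$
If all the indices equal $j_-$, then $J(\mathbf j)=q\ell+\ell/2=j_+$; this is the reason for our choice of $R$. Using this term as a lower bound and \eqref{peak} as an upper bound, we get
$$ S_*=\ell^{O(1)}R^{q\ell}\,b_{j_-}^p/b_{j_+}. $$
Since $\|e_X\|_2=\ell^{O(1)}R^{\ell/2}b_{j_-}$, the first claim follows.

By \eqref{peak} again, the terms in which some index differs from $j_-$ by more than $\ell^{2/3}$ contribute $O(\exp(-c\ell^{1/3})S_*)$ to $S$ and to $S_*$. For the other terms we use the formula
$$ \arg\,(\nu)_{2j}=\sum_{r=0}^{2j-1}\arctan\frac{\omega}{\ell+r}=\omega\log\Big(1+\frac{2j}\ell\Big)+O(1/\ell). $$
In $S_{\mathbf j}$ there is one more factor of $c_j$ than of $\overline{c_j}$. So each of these terms has argument
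$$ \omega\log\Big(1+\frac1p\Big)-\omega\log(1+p)+O(\ell^{-1/3})=-\omega\log p+O(\ell^{-1/3}), $$
and the second claim follows.
\end{proof}

We introduce a parameter $\frac12\leq\tau\leq\frac32$, and define the amplitude $A>0$ and the approximate solution $u_0$ by
\begin{equation}\label{amplitude}
|\kappa|\,S_*A^{2q}=\tau,\qquad u_0:=Ae_X.
\end{equation}
Lemma \ref{phase} gives
\begin{equation}\label{size}
\|u_0\|_2=\ell^{O(1)}\eps,\qquad\text{where } \eps:=\Gamma^{-1/(2q)}\leq e^{-c\ell}.
\end{equation}
Let $\N_0'(u_0)$ be the derivative of $\N_0$ at $u_0$, which is a real-linear map from $V_2$ to $V_0$. We now show that the stems other than $X$ are not amplified enough to reproduce themselves.

\begin{lemma}\label{others}
Let $T:=G^1\N_0'(u_0)$. Then $1+T$ is invertible on $V_2$, and $\|(1+T)^{-1}\|\leq\ell^{O(1)}$.
\end{lemma}

\begin{proof}
By \eqref{binfty}, \eqref{sharp} and \eqref{size} we have $\|T\|\leq\ell^{O(1)}$. The range of $T$ lies in the complex span $E$ of the $e_U$ with $U\neq X$. It suffices to show that $T|_E$ has norm at most $9/10$, since then
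$$ (1+T)^{-1}=1-(1+T|_E)^{-1}T. $$
Different $e_U$ have no monomials in common. It is therefore enough to show, for each low stem $U$ of level $\delta\geq1$ and each $\zeta\in\C$, that
\begin{equation}\label{nine}
T(\zeta e_U)=\zeta'e_U\quad\text{for some } |\zeta'|\leq\tfrac9{10}|\zeta|.
\end{equation}

The expression $\N_0'(u_0)(\zeta e_U)$ is a sum of $p$ terms. In the $r$-th term, the $r$-th copy of $u_0$ is replaced by $\zeta e_U$. If this copy is not conjugated, or if $U$ is of kind (a), then all the monomials in this term have the form $U(X\bar X)^q\xi^h$. If the copy is conjugated and $U$ is of kind (b), then they have stem $\bar UX^2$. This stem is not low, so such a term does not contribute.

We expand each contributing term according to the levels $\mathbf j$ of its $p$ factors, where now $j_r\geq\delta$, and apply Lemma \ref{rank}. Compared with $S_{\mathbf j}$, the coefficient $c_{j_r}$ is multiplied by $j_r!/(j_r-\delta)!$, the factor $J!$ becomes $(J-\delta)!$, and $(q+1)!$ is either unchanged or becomes $q!$. As $\delta\geq1$ and $j_r\leq J$, we have
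$$ \frac{j_r!}{(j_r-\delta)!}\,\frac{(J-\delta)!}{J!}\leq\frac{j_r}{J}. $$
Summing in $r$ and $\mathbf j$, and using $j_1+\dots+j_p\leq p\ell/2$, we conclude that
$$ |\zeta'|\leq|\zeta|\,|\kappa|A^{2q}\sum_{\mathbf j}|S_{\mathbf j}|\,\frac{j_1+\dots+j_p}{q\ell+j_1+\dots+j_p}\leq\frac{p}{2p-1}\,\tau\,|\zeta|. $$
Since $p\geq3$ and $\tau\leq3/2$, this is \eqref{nine}.
\end{proof}

\section{Conclusion of the argument}\label{end-sec}

We can now prove Proposition \ref{main-prop}. Set
$$ \mathcal R_k(u):=(\Delta_k-\Delta_\infty)u+\N_\infty(u)-\N_k(u). $$
By Proposition \ref{large-k}, this maps the ball $\|u\|_2\leq\delta_0$ of $V_2$ into $V_0$, with size and Lipschitz constant $O_\ell(1/\log k)$. In view of \eqref{inverse}, the equation \eqref{profile} will follow if $u=G(\mathcal R_k(u)-\N_\infty(u))$. We write $u=u_0+v$. By \eqref{three}, it suffices to solve the two equations
\begin{align}
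v&=(G^1+G^\flat)\big(\mathcal R_k(u)-\N_\infty(u)\big),\label{outer}\\
A&=\lambda\big(\mathcal R_k(u)-\N_\infty(u)\big).\label{scalar}
\end{align}

We first solve \eqref{outer} for each value of $(\tau,\omega)$. Let
$$ Q(v):=\N_\infty(u_0+v)-\N_0(u_0)-\N_0'(u_0)v. $$
All the monomials of $\N_0(u_0)$ have stem $X$, so $G^1\N_0(u_0)=0$. By Lemma \ref{others}, \eqref{outer} is therefore equivalent to
\begin{equation}\label{fixed}
v=(1+T)^{-1}\Big(-G^\flat\N_\infty(u)-G^1Q(v)+(G^1+G^\flat)\mathcal R_k(u)\Big).
\end{equation}

Put $\theta:=e^{-c_0\ell}$, where the constant $c_0>0$ is so small that $\|G^\flat\|\lesssim\theta^2\Gamma$ and $\eps\leq\theta$. We work on the ball $\|v\|_2\leq\theta\eps$. There $\|u\|_2\leq\ell^{O(1)}\eps\leq\delta_0$ when $\ell$ is large. From the algebra property, \eqref{taylor} and \eqref{binfty} we obtain on this ball
\begin{align*}
\|\N_\infty(u)\|_0&\leq\ell^{O(1)}\eps^p,& \operatorname{Lip}\N_\infty&\leq\ell^{O(1)}\eps^{p-1},\\
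\|Q(v)\|_0&\leq\ell^{O(1)}(\theta^2+\eps^2)\eps^p,& \operatorname{Lip}Q&\leq\ell^{O(1)}(\theta+\eps^2)\eps^{p-1}.
\end{align*}
Recall that $\Gamma\eps^{p-1}=1$. By \eqref{sharp} and Lemma \ref{others}, the right-hand side of \eqref{fixed} has norm at most
$$ \ell^{O(1)}\theta^2\eps+O_\ell(1/\log k), $$
and Lipschitz constant at most $\ell^{O(1)}\theta+O_\ell(1/\log k)$. If we take first $\ell$ and then $k$ large, it is a contraction of the ball into itself, uniformly in $(\tau,\omega)$. Let $v$ be its fixed point.

The operators in \eqref{fixed} are uniformly bounded and strongly continuous in $(\tau,\omega)$, as one sees by testing on monomials. Hence $v$ depends continuously on $(\tau,\omega)$. When $\omega=0$ all these operators preserve the series with real coefficients, so $v$ has real coefficients. Also, \eqref{size} gives $\|v\|_2<\|u_0\|_2$. Since $u_0$ has degree at most $2\ell$, it follows that $u$ has a non-zero term of degree at most $2\ell$.

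It remains to choose $(\tau,\omega)$ so that \eqref{scalar} holds. We have
$$ \|\N_\infty(u)-\N_0(u_0)\|_0\leq\ell^{O(1)}\theta\eps^p, $$
while \eqref{sharp} and \eqref{size} give $|\lambda(f)|/A\leq\ell^{O(1)}\eps^{-p}\|f\|_0$. After division by $A$, the equation \eqref{scalar} thus reads
$$ 1+\kappa SA^{2q}=O(\ell^{O(1)}\theta)+O_\ell(1/\log k). $$
By Lemma \ref{phase} and \eqref{amplitude}, we can write this as
\begin{equation}\label{final}
-\operatorname{sgn}(\kappa)\,\tau\,p^{-i\omega}=1+\mathcal E(\tau,\omega),
\end{equation}
where $\mathcal E$ is continuous, and $|\mathcal E|\leq1/4$ if first $\ell$ and then $k$ are large.

Suppose that $\kappa<0$. We take $\omega=0$, so that $\mathcal E$ is real and \eqref{final} becomes $\tau=1+\mathcal E(\tau,0)$. This has a solution in $[\frac12,\frac32]$ by the intermediate value theorem.

Now suppose that $\kappa>0$. Each point $\zeta$ of the disc $|\zeta-1|\leq1/2$ can be written uniquely as $\zeta=-\tau p^{-i\omega}$ with
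$$ \frac12\leq\tau\leq\frac32,\qquad \frac{\pi}{2\log p}\leq\omega\leq\frac{3\pi}{2\log p}<5, $$
and $(\tau,\omega)$ depends continuously on $\zeta$. The map $\zeta\mapsto1+\mathcal E(\tau,\omega)$ sends this disc into itself, so Brouwer's theorem provides a solution of \eqref{final}.

In both cases $u$ solves \eqref{profile}. This establishes Proposition \ref{main-prop}, and with it Theorem \ref{main} and Corollary \ref{class}. \qed

\end{document}
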